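\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\C{{\mathbf C}}
\def\F{{\mathbf F}}
\def\P{{\mathbf P}}
\def\A{{\mathcal A}}
\def\O{{\mathcal O}}
\def\m{{\mathfrak m}}
\def\h{{\mathfrak h}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Gal{\mathrm{Gal}}
\def\Sp{\mathrm{Sp}}
\def\ad{\mathrm{ad}}
\def\tr{\mathrm{tr}}
\def\Res{\mathrm{Res}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{Families of pairwise non-isogenous hyperelliptic jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Ellenberg, Elsholtz, Hall and Kowalski \cite{EEHK} showed that if $h$ is a separable polynomial of degree $2g$ over a number field $F$, then the jacobian of
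$$y^2=h(x)(x-t)$$
is absolutely simple for all but finitely many $t\in F$. Zarhin \cite{Zarhin} gave conditions on the Galois group of $h$ that exclude extra endomorphisms for every $t\in F$. Both arguments need $t$ to stay in a fixed field. It is pointed out in \cite{EEHK} that it is not clear whether, for $g\ge3$, the exceptional {\sl complex} values of $t$ are finite in number.

Statements of this kind are predicted by the Zilber--Pink conjecture. Let $X$ be an irreducible subvariety of a Shimura variety, such as the moduli space $\A_g$ of principally polarized abelian varieties or a power of it. Assume that $X$ is Hodge generic, i.e., lies in no proper special subvariety. In Pink's form \cite{Pink} the conjecture says that the points of $X$ lying on special subvarieties of codimension $>\dim X$ are not Zariski dense in $X$.

For varieties that are not defined over $\bar\Q$, see \cite{BD}, \cite{KT}. Over $\bar\Q$ the case of special points of $\A_g$ is settled \cite{Tsimerman}, and there are results for curves; see, for instance, \cite{DO}, \cite{OpenAI}, \cite{Papas} for $\A_g$ and \cite{Orr} for $\A_g\times\A_g$. We know of no Hodge generic $X\subset\A_g$ over $\bar\Q$ with $2\le\dim X\le g-2$ for which a proof of the conjecture has appeared.

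Here we establish the conjecture for certain subvarieties of arbitrary dimension defined over $\Q$, and for all their powers. For $g\ge70(d+1)$ we construct $h\in\Z[x]$ such that, in the $d$-parameter family of genus $g$ curves
$$y^2=h(x)u(x),\qquad u\in\C[x],\quad \deg u\le d,$$
{\sl every} smooth member has a jacobian with Hodge group $\Sp_{2g}$, and {\sl no two} smooth members have isogenous jacobians. The dimension is optimal up to the constant factor. The conjecture for an arbitrary $h$ is not addressed.

The argument takes place at one prime $p$. We choose $h$ so that, whatever $u$ is, most of the genus of the stable reduction is carried by components whose jacobians are simple and mutually non-isogenous. A homomorphism of jacobians has to respect the $p$-adic periods along most of these components. Modulo $p$, the periods of $P(x)\,dx/y$ are Taylor coefficients of $P$ times a unit. Hence the homomorphism yields an operator on polynomials that preserves many divisibility conditions, and such an operator is scalar. This is related to the known fact that a smoothable stable map contracting an elliptic tail has zero derivative at the node \cite{Vakil}. A $p$-adic proof that a set of unlikely intersections is empty was given by Stoll \cite{Stoll} for torsion sections of the Legendre family.

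\section{Main results}
\label{mainr}

Let $d\ge1$ and $g\ge 2$, and let $h\in\Z[x]$ be separable of degree $2g+2-d$. We write $S\subset\P^d$ for the open set of polynomials $u$ of degree $d$ or $d-1$, taken up to scalars, for which $hu$ is separable. For $u\in S(\C)$ let $C_u$ be the smooth projective model of $y^2=h(x)u(x)$, and let $J_u$ be its jacobian. We have $\dim J_u=g$.

\begin{thm}
\label{main}
If $g\ge70(d+1)$ then $h$ can be chosen so that the following hold.
\begin{enumerate}
\item[(i)] $\End(J_u)=\Z$ for all $u\in S(\C)$.
\item[(ii)] $\Hom(J_w,J_u)=0$ for all distinct $u,w\in S(\C)$.
\item[(iii)] For all $n\ge 1$ and all distinct $u_1,\dots,u_n\in S(\C)$, the Hodge group of $J_{u_1}\times\dots\times J_{u_n}$ is $(\Sp_{2g})^n$.
\end{enumerate}
\end{thm}

\begin{cor}
For such $h$, the image in $\A_g^n$ of a point of $S^n$ lies on a proper special subvariety if and only if two of its coordinates coincide. The closure $X\subset\A_g$ of the image of $S$ is Hodge generic, has dimension $d$ and is defined over $\Q$, and Pink's conjecture holds for $X^n\subset\A_g^n$ for every $n\ge1$.
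\end{cor}

Indeed, a point with Hodge group $(\Sp_{2g})^n$ lies on no proper special subvariety, while the diagonals are special. The map $S\to\A_g$ is injective by (ii), and the image of the complement of the diagonals contains a dense open subset of $X^n$.

\begin{rem}
For $g\ge4$, a Hodge generic subvariety of $\A_g$ of dimension at least $g$ has a dense set of points with smaller Hodge group \cite{KU}. So $d$ cannot grow faster than linearly in $g$.
\end{rem}

We deduce Theorem \ref{main} from an explicit criterion.

\begin{defn}
Let $p$ be an odd prime. A {\sl tail} at $p$ is a monic polynomial $\tau\in\Z[Z]$ of odd degree $\ge5$, separable modulo $p$, such that the jacobian $B$ of $Y^2=\tau(Z)$ over $\F_p$ has the following property: $\End(B_{\bar\F_p})\otimes\Q$ is a field generated by the Frobenius endomorphism. In particular, $B$ is absolutely simple.
\end{defn}

\begin{thm}
\label{crit}
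Let $p>2g+2$ be a prime, and let $\tau_1,\dots,\tau_N$ be tails at $p$ whose jacobians $B_j$ are pairwise non-isogenous over $\bar\F_p$. Let $s\ge N+d+1$. Put $\tau_j=Z^2-1$ for $N<j\le N+d+1$ and $\tau_j=Z$ for $N+d+1<j\le s$. Put
$$m_j=\deg\tau_j,\qquad \mu_j=m_j-1,\qquad \mu=\max_j\mu_j,\qquad M_0=\mu_1+\dots+\mu_N.$$
Assume that $m_1+\dots+m_s=2g+2-d$ and
\begin{equation}
\label{hyp}
2M_0\ge3g+(4d+2)\mu .
\end{equation}
Then (i)--(iii) of Theorem \ref{main} hold for
$$h(x)=\prod_{j=1}^s p^{m_j}\,\tau_j\Bigl(\frac{x-j}{p}\Bigr).$$
\end{thm}

\begin{rem}
\label{size}
The $j$th factor of $h$ is separable and congruent to $(x-j)^{m_j}$ modulo $p$. As $s<p$, the polynomial $h$ is separable. Since $M_0\le2g$, inequality \eqref{hyp} gives $g\ge(4d+2)\mu$.
\end{rem}

Both theorems are proved in \S\ref{final}.

\section{Linear operators on polynomials}
\label{operators}

In this section $k$ is a field of characteristic $p$. A subscript $<n$ on a polynomial ring denotes the polynomials of degree less than $n$.

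\begin{lem}
\label{jets}
Let $0<2\mu<p$ and $R=k[z]/(z^\mu)$. For $L\in\End_k(R)$ put $\ad(L)=Lz-zL$.
\begin{enumerate}
\item[(a)] $\ad^{2\mu}(L)=0$.
\item[(b)] If $\ad^n(L)$ is multiplication by $r=\sum_{i<\mu}r_iz^i$, then $r_i=0$ whenever $2i<n$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the binomial formula and $z^\mu=0$. For (b), define $f\in\End_k(R)$ by $f(z^l)=l(\mu-l)z^{l-1}$. Then $\ad(f)$ multiplies $z^l$ by $\mu-1-2l$, so $\ad^2(f)=-2z$ and $\ad^3(f)=0$. By the Leibniz rule, $\ad^{2i+1}(f^i)=0$. If $2i<n$ and $i<\mu$, we get
$$\tr(rf^i)=(-1)^n\,\tr\bigl(L\,\ad^n(f^i)\bigr)=0.$$
On the other hand,
$$\tr(rf^i)=r_i\,(i!)^2\sum_{l=i}^{\mu-1}\binom li\binom{\mu+i-1-l}{i}=r_i\,(i!)^2\binom{\mu+i}{2i+1}.$$
Since $2i+1\le\mu+i<p$, this forces $r_i=0$.
\end{proof}

\begin{prop}
\label{mult}
Let $a_j$ $(j\in I)$ be finitely many distinct elements of $k$. Let $1\le\mu_j\le\mu<p/2$ and $\delta\ge0$ be integers, and put $M=\sum_{j\in I}\mu_j$. Assume that
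$$g\ge3\mu,\qquad M\ge g+\delta+2\mu,\qquad M>2(\delta+2)\mu .$$
Let $T:k[x]_{<g}\to k[x]_{<g+\delta}$ be a linear map that, for every $j$, sends multiples of $(x-a_j)^{\mu_j}$ to multiples of $(x-a_j)^{\mu_j}$. Then $T$ is multiplication by a polynomial of degree at most $\delta$.
\end{prop}

\begin{proof}
Define $T_n:k[x]_{<g-n}\to k[x]_{<g+\delta+n}$ for $0\le n\le2\mu$ by
$$T_0=T,\qquad T_{n+1}(P)=T_n(xP)-x\,T_n(P).$$
Each of the spaces $k[x]_{<g-n}$ maps onto $R_j=k[x]/(x-a_j)^{\mu_j}$. By assumption $T$ induces an operator $L_j$ on $R_j$, and then $T_n$ induces $\ad^n(L_j)$, where $z=x-a_j$. By Lemma \ref{jets}(a), the values of $T_{2\mu}$ are divisible by a polynomial of degree $M\ge g+\delta+2\mu$. Hence $T_{2\mu}=0$.

We may assume $T\ne0$. Let $n<2\mu$ be the largest index with $T_n\ne0$. Since $T_{n+1}=0$, the map $T_n$ is multiplication by $r=T_n(1)\neq 0$. Applying it to $x^{g-n-1}$, we see that $\deg r\le\delta+2n$. By Lemma \ref{jets}(b), the order of $r$ at $a_j$ is at least $\min(n/2,\mu_j)\ge n\mu_j/(2\mu)$. Therefore
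$$\frac{nM}{2\mu}\le\delta+2n .$$
For $n\ge1$ this contradicts $M>2(\delta+2)\mu$. So $n=0$.
\end{proof}

\section{Tails and their periods}
\label{periods}

We keep the hypotheses of Theorem \ref{crit} and fix a field isomorphism $\C\cong\bar\Q_p$. Any finite number of parameters $u$, and of homomorphisms between their jacobians, are then defined over a finite extension $K$ of $\Q_p$. We enlarge $K$ whenever convenient; in particular, our curves have stable reduction over $K$. Let $\O$, $\m$ and $k$ be the ring of integers, its maximal ideal and the residue field. A bar denotes reduction.

Let $j\le N+d+1$ and $m=m_j$. Let $Y_j$ be the smooth affine curve $Y^2=\tau_j(Z)$ over $\Z_p$, and let $Y_j(\rho)$ be the affinoid $|Z|\le\rho$ over $K$. A function or form is {\sl overconvergent} if it is defined on $Y_j(\rho)$ for some $\rho>1$. Let $H_j$ be the space of overconvergent $1$-forms modulo differentials of overconvergent functions. We use the following standard facts of Monsky--Washnitzer cohomology (see \cite{Put}, \cite{Kedlaya}).
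\begin{itemize}
\item The forms $Z^a\,dZ/Y$ with $0\le a\le m-2$ give a basis of $H_j$.
\item The Frobenius of $Y_j\otimes\F_p$ lifts to an overconvergent endomorphism $\varphi$ of $Y_j(1)$.
\item For $j\le N$, the space $H_j$ is the de Rham cohomology of the complete curve, with cup product $\Res_\infty(\eta'\int\eta)$. The operator $\varphi^*$ multiplies the cup product by $p$ and has the same characteristic polynomial as the Frobenius $\pi_j$ of $B_j$.
\end{itemize}

For $G\in\O[[z]]$ the form $\omega_j(G)=G(pZ)\,dZ/Y$ is overconvergent. Let $\lambda_j(G)\in K[z]_{<\mu_j}$ be the unique polynomial for which $\omega_j(\lambda_j(G))$ has the same class in $H_j$. We identify the reduction of $\O[z]_{<\mu_j}$ with $R_j=k[z]/(z^{\mu_j})$.

\begin{lem}
\label{taylor}
The polynomial $\lambda_j(G)$ lies in $\O[z]_{<\mu_j}$, and its reduction is the image of $G$ in $R_j$.
\end{lem}

\begin{proof}
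We reduce degrees as in \cite{Kedlaya}. For $n\ge0$,
$$2\,d(Z^nY)=(2nZ^{n-1}\tau_j+Z^n\tau_j')\,\frac{dZ}{Y},$$
and the polynomial in brackets has leading term $(2n+m)Z^{n+m-1}$. By induction,
$$Z^{n+m-1}\frac{dZ}Y=\sum_{a=0}^{m-2}c_{n,a}Z^a\frac{dZ}Y+d\bigl(F_n(Z)Y\bigr),$$
where $\deg F_n\le n$, and the $c_{n,a}$ and the coefficients of $F_n$ have denominators dividing $(2n+m)!$. By Remark \ref{size}, $p>2m$, so
$$v_p\bigl((2n+m)!\bigr)\le\frac{2n+m}{p-1}\le\frac{n+1}2 .$$
The coefficient of $z^a$ in $\lambda_j(z^{n+m-1})$ is $p^{n+m-1-a}c_{n,a}$, which thus has valuation at least $(n+1)/2$. The coefficients of $p^{n+m-1}F_n$ obey the same bound. Hence we may sum over the monomials of $G$, and the sum of the primitives is overconvergent. The lemma follows.
\end{proof}

For $j\le N$ we rescale the cup product to a pairing on $K[z]_{<\mu_j}$:
$$\langle G,G'\rangle=p^{2-m}\,\Res_\infty\Bigl(\omega_j(G')\int\omega_j(G)\Bigr).$$
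A {\sl similitude} is an operator that multiplies this pairing by a scalar.

\begin{lem}
\label{pairing}
The pairing is integral on $\O[z]_{<\mu_j}$ and is nonzero on $R_j$. On $R_j$ we have $\langle1,z^{m-3}\rangle=0$, and there is $\kappa\in k^*$ such that for all $\xi=\xi_0+\xi_1z+\cdots\in R_j$
$$\langle\xi,\xi z^{m-3}\rangle=\kappa\,\xi_0\xi_1,\qquad \langle\xi,z^{m-3}\rangle+\langle1,\xi z^{m-3}\rangle=\kappa\,\xi_1 .$$
\end{lem}

\begin{proof}
Choose a parameter $t$ at infinity with $Z=t^{-2}$ and $Y\sim t^{-m}$. Then
$$Z^a\,dZ/Y=-2t^{m-2a-3}(1+\cdots)\,dt,$$
where the series lies in $\Z_p[[t^2]]$. So for $0\le a,b\le m-2$ the number $\langle z^a,z^b\rangle$ equals $0$ if $a+b<m-2$ and equals $4/(m-2a-2)$ if $a+b=m-2$. If $a+b>m-2$ then it lies in $p^{a+b+2-m}\Z_p$, because the terms of the primitive that contribute to the residue have exponents of absolute value less than $m$. This gives the assertions, with
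$$\kappa=\frac4{m-4}+\frac4{m-2}=\frac{8(m-3)}{(m-2)(m-4)} .$$
It is nonzero in $k$, since $5\le m<p$.
\end{proof}

Now let $u\in S(\C)$, scaled so that $u\in\O[x]$ and $\bar u\ne0$. Call an index $j\le N+d+1$ {\sl free} for $u$ if $\bar u(j)\ne0$. At most $d$ indices are not free. For a free $j$ put $z=x-j$, and view polynomials in $x$ as series in $z$. We have
$$hu=p^m\tau_j(z/p)\,e_{u,j}(z)^{-2}\quad\text{with}\quad e_{u,j}\in\O[[z]]^*.$$
For $\rho$ close to $1$, the formulas $x=j+pZ$, $y=p^{m/2}Y/e_{u,j}(pZ)$ identify $Y_j(\rho)$ with an affinoid subdomain of $C_u$. Composing with an Abel--Jacobi map, we get $\iota_{u,j}:Y_j(\rho)\to J_u$. We identify $P\in K[x]_{<g}$ with the invariant form on $J_u$ that restricts to $P\,dx/y$. Then
\begin{equation}
\label{pull}
\iota_{u,j}^*(P)=p^{1-m/2}\,\omega_j(e_{u,j}P).
\end{equation}

Let $\mathcal J_u$ be the N\'eron model of $J_u$. By \cite{BS}, every rigid morphism from the generic fiber of a smooth formal $\O$-scheme to $J_u$ extends to a formal morphism to the completion of $\mathcal J_u$. So every morphism $\psi:Y_j(\rho)\to J_u$ has a reduction $\bar\psi:Y_j\otimes k\to\mathcal J_u\otimes k$.

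\begin{lem}
\label{exact}
If $\rho>1$ and $\bar\psi$ is constant, then $\psi^*\omega$ has class zero in $H_j$ for every invariant form $\omega$ on $J_u$.
\end{lem}

\begin{proof}
After a translation $\bar\psi=0$. We work with Berkovich spaces. Then $\psi$ maps $Y_j(1)$ into the formal fiber of the origin, which is an open polydisc and is open in $J_u^{\rm an}$. The $Y_j(\rho')$ with $\rho'>1$ are compact and their intersection is $Y_j(1)$, so one of them is also mapped into this polydisc. There the closed form $\omega$ has a primitive.
\end{proof}

The identity component of $\mathcal J_u\otimes k$ is an extension of an abelian variety $\bar J_u$ by a torus, whose dimension we denote by $t_u$. Homomorphisms and polarizations pass functorially to the abelian parts. The variety $\bar J_u$ is the product of the jacobians of the normalized components of the stable reduction of $C_u$, and the canonical polarization of $J_u$ induces the product polarization (\cite{SGA}, Exp.~IX; \cite{BLR}, Ch.~9).

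If $j\le N$ is free for $u$, then the subdomain $Y_j(1)\subset C_u$ has smooth reduction of positive genus, so it gives one of these components. The homomorphism $i_{u,j}:B_j\to\bar J_u$ induced by $\bar\iota_{u,j}$ is the inclusion of the corresponding factor.

\begin{prop}
\label{relation}
Let $\phi:J_w\to J_u$ be a homomorphism, and let $\Phi$ be the operator $\phi^*$ on $K[x]_{<g}$. Let $j\le N$ be free for $u$ and for $w$, and suppose that $B_j$ has multiplicity one as a geometric isogeny factor of $\bar J_u$. Then there is an operator $L_j$ on $K[z]_{<\mu_j}$ such that
\begin{equation}
\label{rel}
\lambda_j\bigl(e_{w,j}\Phi(P)\bigr)=L_j\,\lambda_j(e_{u,j}P)\qquad\text{for all }P\in K[x]_{<g}.
\end{equation}
If $\phi$ pulls back the canonical polarization of $J_u$ to a multiple of that of $J_w$, then $L_j$ is a similitude.
\end{prop}

\begin{proof}
By the multiplicity assumption, $\Hom(B_j,\bar J_u)\otimes\Q=i_{u,j}\circ\Q[\pi_j]$. So
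$$\bar\phi\circ i_{w,j}=i_{u,j}\circ q(\pi_j),\qquad q(X)=\frac1n\sum_an_aX^a,$$
with integers $n>0$ and $n_a$. For $\rho>1$ close to $1$ consider
$$\psi=n\,\phi\circ\iota_{w,j}-\sum_an_a\,\iota_{u,j}\circ\varphi^a:\ Y_j(\rho)\to J_u .$$
The map $\bar\psi$ induces the zero homomorphism $B_j\to\bar J_u$, so its image lies in a translate of the torus. The curve $Y_j\otimes\bar k$ has one point at infinity and hence no nonconstant units. Therefore $\bar\psi$ is constant. Lemma \ref{exact} and \eqref{pull} now give \eqref{rel}, with $L_j$ the operator corresponding to $q(\varphi^*)$.

Suppose that $\phi$ multiplies the polarization by $c\in\Q$. Then so do $\bar\phi$ and $q(\pi_j)$, which means that $q(p/\pi_j)\,q(\pi_j)=c$. As $B_j$ has a commutative endomorphism algebra, the characteristic polynomial of $\pi_j$ is its minimal polynomial \cite{Tate}. Hence $q(p/\varphi^*)\,q(\varphi^*)=c$. Since $p/\varphi^*$ is the adjoint of $\varphi^*$, the operator $q(\varphi^*)$ multiplies the cup product by $c$.
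\end{proof}

\section{Proofs of the main results}
\label{final}

We begin with Theorem \ref{crit}. Let $u,w\in S(\C)$, and let $M_u$ be the sum of the $\mu_j$ over the $j\le N$ that are free for $u$. Then $M_u\ge M_0-d\mu$. Since $\mu_j=2\dim B_j$, the variety $\bar J_u$ is the product of these $B_j$ and of an abelian variety $B'$ with
\begin{equation}
\label{dims}
2\dim B'+2t_u=2g-M_u .
\end{equation}
Let $I$ be the set of $j\le N$ that are free for $u$ and $w$ and for which $B_j$ is not a geometric isogeny factor of $B'$. Proposition \ref{relation} applies to every $j\in I$. The $B_j$ are simple and pairwise non-isogenous, so \eqref{hyp} yields
$$M:=\sum_{j\in I}\mu_j\ \ge\ M_u-(2g-M_u)-d\mu\ \ge\ 2M_0-2g-3d\mu\ \ge\ g+(d+2)\mu .$$
In view of Remark \ref{size}, the inequalities of Proposition \ref{mult} hold for $0\le\delta\le d$. Also $\#I\ge M/\mu>2d$. This has the following consequence.

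\smallskip
$(*)$ {\sl If $f\in k[x]$ has degree $\le d$ and the derivative of $f/\bar u$ vanishes at every $j\in I$, then $f/\bar u$ is constant.}
\smallskip

Indeed, $f'\bar u-f\bar u'$ has degree $<2d$, so it vanishes, and a rational function of degree $<p$ with zero derivative is constant.

\begin{lem}
\label{rigid}
Let $\Phi\ne0$ and $L_j$ $(j\in I)$ be operators satisfying \eqref{rel}. Suppose that $w=u$, or that all $L_j$ are similitudes. Then $\Phi$ is scalar and $w$ is proportional to $u$.
\end{lem}

\begin{proof}
We may multiply $\Phi$, $w$ and the $e_{w,j}$ by constants, since this only multiplies the $L_j$ by constants. By Lemma \ref{taylor} and Nakayama's lemma, the map
\begin{equation}
\label{onto}
\O[x]_{<g}\to\O[z]_{<\mu_j},\qquad P\mapsto\lambda_j(e_{u,j}P),
\end{equation}
is surjective. Fix $j_0\in I$.

{\bf Step 1: reduction modulo $\m$.} Scale $\Phi$ so that it preserves $\O[x]_{<g}$ and $\bar\Phi\ne0$. By \eqref{rel} and the surjectivity of \eqref{onto}, each $L_j$ is integral, and
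$$\bar e_{w,j}\,\bar\Phi(P)=\bar L_j(\bar e_{u,j}P)\quad\text{in }R_j\qquad (P\in k[x]_{<g}).$$
Thus $\bar\Phi$ preserves divisibility by $(x-j)^{\mu_j}$. By Proposition \ref{mult} with $\delta=0$, it is scalar. Rescale $\Phi$ so that the polynomial $\Phi(1)$ takes the value $1$ at $j_0$. Then $\bar\Phi=1$, and $\bar L_j$ is multiplication by the unit $\xi=\bar e_{w,j}/\bar e_{u,j}$, which satisfies $\xi^{-2}=\bar w/\bar u$.

If $L_j$ is a similitude then its multiplier is integral, and Lemma \ref{pairing} gives $\kappa\xi_0\xi_1=0$. So $\xi_1=0$, and by $(*)$ the function $\bar w/\bar u$ is constant. This is also true when $w=u$. Scale $w$ so that $w(j_0)=u(j_0)$. Then $\bar w=\bar u$, and we may take $e_{w,j}=e_{u,j}(w/u)^{-1/2}$, with the root given by the binomial series.

{\bf Step 2: the first nonzero term.} Suppose that $(\Phi,w)\ne(1,u)$. Write
$$\Phi=1+\epsilon\Psi,\qquad w=u+\epsilon v,$$
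where $0\ne\epsilon\in\m$, and $\Psi$ and $v$ are integral with $(\bar\Psi,\bar v)\ne(0,0)$. Both $\Psi(1)$ and $v$ vanish at $j_0$. Put $T(P)=u\Psi(P)-vP/2$. For $P\in\O[x]_{<g}$ we have
$$e_{w,j}\Phi(P)\equiv e_{u,j}P+\epsilon\,e_{u,j}T(P)/u\pmod{\epsilon^2\O[[z]]}.$$
Apply $\lambda_j$ and use \eqref{rel} and the surjectivity of \eqref{onto}. We find that $L_j=1+\epsilon E_j$ with $E_j$ integral, and that
$$\bar E_j(\bar e_{u,j}P)=\bar e_{u,j}\,\bar T(P)/\bar u\quad\text{in }R_j\qquad (P\in k[x]_{<g}).$$
By Proposition \ref{mult} with $\delta=d$, the map $\bar T$ is multiplication by a polynomial. Hence $\bar\Psi(P)=\bar\Psi(1)P$ for all $P$. Taking $P=x^{g-1}$ shows that $\bar\Psi(1)$ is constant, and it vanishes at $j_0$. So $\bar\Psi=0$ and $\bar v\ne0$.

In particular $w\ne u$, so the $L_j$ are similitudes. The multiplier of $L_j$ has the form $1+\epsilon\nu$ with $\nu\in\O$, and therefore
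$$\langle\bar E_j(1),z^{m_j-3}\rangle+\langle1,\bar E_j(z^{m_j-3})\rangle=\bar\nu\,\langle1,z^{m_j-3}\rangle=0 .$$
Now $\bar E_j$ is multiplication by $-\bar v/(2\bar u)$. By Lemma \ref{pairing}, the derivative of $\bar v/\bar u$ vanishes at every $j\in I$. By $(*)$ this function is constant, and it vanishes at $j_0$. So $\bar v=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of (i) and (ii) in Theorem \ref{crit}]
Let $\phi\in\End(J_u)$. By Proposition \ref{relation} and Lemma \ref{rigid}, it acts on invariant forms by a scalar. If this complex number were not real, then $J_u$ would be isogenous to a power of an elliptic curve. That is impossible, since $\bar J_u$ has an absolutely simple factor $B_j$ of dimension $\ge2$. A real scalar that preserves the period lattice is an integer. This proves (i).

By (i), the N\'eron--Severi group of $J_w$ has rank one. So a nonzero $\phi:J_w\to J_u$ pulls back the canonical polarization to a multiple of the canonical polarization. The $L_j$ are then similitudes, and Lemma \ref{rigid} shows that $w=u$ in $S$. This proves (ii).
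\end{proof}

For (iii) we need a lemma on toric reduction. Arguments of this type are known from work on Morita's conjecture; see \cite{Paugam}.

\begin{lem}
\label{hodge}
Let $A$ be a $g$-dimensional abelian variety over $K$ with $\End(A_\C)=\Z$. Suppose that $A$ has semistable reduction of toric rank $t$, where $0<t<g/2$. Then the Hodge group of $A_\C$ is $\Sp_{2g}$.
\end{lem}

\begin{proof}
The Lie algebra $\h$ of the Hodge group is semisimple and acts absolutely irreducibly on $V=H_1(A_\C,\Q)$. So $V_\C$ is a tensor product of irreducible representations of the simple factors of $\h_\C$. The Hodge cocharacter has only two weights, so it projects nontrivially to exactly one factor. By the minimality of the Hodge group, $\Gal(\bar\Q/\Q)$ permutes the factors transitively.

Let $\ell\ne p$ be a prime. An open subgroup of $\Gal(\bar K/K)$ acts on $V\otimes\Q_\ell$ through the Mumford--Tate group \cite{Hodge}. The logarithm of a suitable element of inertia has square zero and rank $t$ (\cite{SGA}, Exp.~IX), so $\h\otimes\Q_\ell$ contains such an operator. An element of square zero has a nonzero component in only one simple factor, and this factor is fixed by $\Gal(\bar\Q_\ell/\Q_\ell)$. By Chebotarev's theorem, every element of $\Gal(\bar\Q/\Q)$ fixes some factor. A transitive group of permutations of a finite set with more than one element contains an element without fixed points. Hence $\h_\C$ is simple.

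By \cite[1.3]{Shimura}, $\h_\C$ is of classical type and $V_\C$ is minuscule. As $V$ is symplectic, either $\h=\mathfrak{sp}_{2g}$, or $V_\C$ is the $n$th exterior power of the standard representation of $\mathfrak{sl}_{2n}$, or $V_\C$ is a spin or half-spin representation of $\mathfrak{so}_n$ with $n\ge7$. In the last two cases a long root vector has rank $\binom{2n-2}{n-1}>\frac14\binom{2n}n$ and $\frac14\dim V$ respectively. Its orbit lies in the closure of every nonzero nilpotent orbit. So in those cases $t\ge g/2$, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of (iii) in Theorem \ref{crit}]
By \eqref{dims} and \eqref{hyp},
$$2t_u\le2g-M_0+d\mu<g/2.$$
At least one of the $d+1$ indices $j$ with $m_j=2$ is free for $u$. For this $j$, Lemma \ref{taylor} and \eqref{pull} show that $\iota_{u,j}^*(1)$ has nonzero class in $H_j$. By Lemma \ref{exact}, $\bar\iota_{u,j}$ is not constant. Since $Y_j\otimes k$ is a rational curve, $t_u>0$. By Lemma \ref{hodge}, the Hodge group of $J_u$ is $\Sp_{2g}$.

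Let $u\ne w$. By Goursat's lemma, the Hodge Lie algebra of $J_u\times J_w$ is either $\mathfrak{sp}_{2g}\times\mathfrak{sp}_{2g}$ or the graph of an isomorphism. In the second case its representations on the two homology groups are isomorphic, because $\mathfrak{sp}_{2g}$ has only one irreducible representation of dimension $2g$. Then $\Hom(J_w,J_u)\ne0$, which contradicts (ii). Finally, a subalgebra of a product of simple Lie algebras that surjects onto each pair of factors is the whole product \cite{Ribet}.
\end{proof}

It remains to find tails.

\begin{lem}
\label{tails}
For every $N$ there are infinitely many primes $p$ at which there exist $N$ tails of degree $9$ with pairwise geometrically non-isogenous jacobians.
\end{lem}

\begin{proof}
Let $b$ be a common multiple of the orders of all roots of unity of degree $\le56$ over $\Q$. Choose distinct primes $\ell_1,\dots,\ell_N>\max(2b,10)$, and let $n$ be their product. The monodromy group of the family of curves $Y^2=\tau(Z)$, with $\tau$ monic and separable of degree $9$, contains the principal congruence subgroup of level $2$ in $\Sp_8(\Z)$ \cite{ACampo}. So it maps onto $\Sp_8(\Z/n\Z)$. By the geometric Chebotarev theorem \cite[Ch.~9]{KS}, for every sufficiently large prime $p\equiv1\pmod n$, each conjugacy class of $\Sp_8(\Z/n\Z)$ is the class of Frobenius on the $n$-torsion of some member over $\F_p$.

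Choose $\tau_j$ modulo $p$ as follows. Modulo $\ell_j$, the Frobenius $\pi_j$ generates a cyclic torus of order $\ell_j^4+1$. Modulo $\ell_i$ for $i\ne j$, it has eight distinct eigenvalues in $\F_{\ell_i}$.

The subgroup of order $\ell_j^4+1$ in $\F_{\ell_j^8}^*$ meets the proper subfields only in $\pm1$. Hence $\pi_j$ and $\pi_j^b$ have irreducible characteristic polynomials modulo $\ell_j$, and so over $\Q$. A ratio of two distinct eigenvalues of $\pi_j$ has degree $\le56$, and its $b$th power is not $1$. It is therefore not a root of unity, and every positive power of $\pi_j$ has degree $8$. By Tate's theorem \cite{Tate}, the geometric endomorphism algebra of $B_j$ is the field $\Q(\pi_j)$. The prime $\ell_j$ is inert in $\Q(\pi_j)$ and splits completely in $\Q(\pi_i)$ for $i\ne j$. So the $B_j$ are pairwise geometrically non-isogenous, and any monic lifts of the $\tau_j$ to $\Z[Z]$ will do.
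\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $2g-3d=9N+r$ with $0\le r\le8$. Take $p>2g+2$ and $\tau_1,\dots,\tau_N$ as in Lemma \ref{tails}, and put $s=N+d+1+r$. Then $\sum m_j=2g+2-d$, $\mu=8$ and $M_0=8N\ge8(2g-3d-8)/9$. Inequality \eqref{hyp} holds as soon as $5g\ge336d+272$, which follows from $g\ge70(d+1)$. Now apply Theorem \ref{crit}.
\end{proof}

\begin{ex}
Let $m\ge5$ and $p\equiv1\pmod m$ be primes. Then $Z^m-1$ is a tail at $p$. Indeed, the jacobian of $Y^2=Z^m-1$ has complex multiplication by $\Z[\zeta_m]$, of type $\{1,\dots,(m-1)/2\}$. This set has trivial stabilizer in $(\Z/m\Z)^*$, and $p$ splits completely in $\Q(\zeta_m)$. By the Shimura--Taniyama formula, the ideal generated by Frobenius has trivial stabilizer as well. So every positive power of Frobenius generates $\Q(\zeta_m)$, and Tate's theorem applies.

Let $m_1,\dots,m_{44}$ be the primes from $5$ to $199$; their sum is $4222$. Let $p$ be any prime congruent to $1$ modulo their product, and put
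$$h(x)=\prod_{j=1}^{44}\bigl((x-j)^{m_j}-p^{m_j}\bigr)\prod_{j=45}^{47}\bigl((x-j)^2-p^2\bigr).$$
Take $d=2$. Then $g=2114$, $\mu=198$ and $M_0=4178$, and \eqref{hyp} reads $8356\ge8322$. The $B_j$ have different dimensions, so Theorem \ref{crit} applies. Thus, as $(a,b)$ runs through all points of $\C^2$ for which the right-hand side is separable, the jacobians of the curves
$$y^2=h(x)(x^2+ax+b)$$
have Hodge group $\Sp_{2g}$ and are pairwise non-isogenous.
\end{ex}

\end{document}
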